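\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ld}{ld}
\newcommand{\eHK}{e_{\mathrm{HK}}}

\begin{document}

\title{On the lengths of Frobenius reductions of mixed difference ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a twisted Lang--Weil estimate with multiplicities for every finite system of difference equations of finite total dimension $d$. The scheme obtained by replacing the translation with the $q$-th power map has length $cq^{d}+O(q^{d-1/2})$, where $c$ is a sum of Hilbert--Kunz multiplicities attached to the prime components, reflexive or not, of the mixed ideal of the system. The result contains both E. Hrushovski's estimate and, for affine varieties, P. Monsky's theorem on the Hilbert--Kunz function. The proof is uniform in the characteristic and does not use the Weil conjectures.
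\end{abstract}

\maketitle

\section{Introduction}

The difference schemes of E. Hrushovski \cite{Hrushovski} are built from mixed difference ideals, and the Frobenius map explains this choice. A system of difference equations becomes a system of algebraic equations when the translation $\sigma$ is replaced by $a\mapsto a^{q}$. The whole mixed ideal generated by the system vanishes on the resulting scheme, its {\em Frobenius reduction}, with no need to discard nilpotents. A. Levin \cite{Levin} showed that mixed ideals fail the ascending chain condition, whereas W. Li and J. Wang \cite{LW} recently proved it for radical mixed ideals. Thus the underlying space of a difference scheme is now well understood, and its nilpotent structure is not. The same is true of the counting problem for which the theory was created. The twisted Lang--Weil estimate of \cite{Hrushovski} (see also \cite{SV, DH}) gives the number of {\em points} of a Frobenius reduction. For its {\em length}, upper bounds go back to \cite{Hrushovski}, and multiplicities in difference geometry are studied in \cite{Tomasic}, but to our knowledge no general asymptotic formula was known. Such a formula has to involve more than degrees of field extensions. For instance, if $f(0)=0$, then the system $f(y)=\sigma(y)=0$ has just one solution, and the lengths of its reductions form the Hilbert--Kunz function of the singularity $f=0$. The leading coefficient of this function exists by a theorem of P. Monsky \cite{Monsky}, and it can be irrational \cite{Brenner}.

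In this paper, we find the formula. For any finite system $S$ of finite total dimension $d$, the length of a Frobenius reduction is
$$\Big(\sum_{P}e(P)\Big)q^{d}+O\big(q^{d-1/2}\big),$$
where $P$ runs over the prime difference ideals of total dimension $d$ that contain $S$, and $e(P)\geq 1$ is the Hilbert--Kunz multiplicity of an explicit module (Theorems~\ref{thm:geometric} and~\ref{thm:main}). No reducedness, reflexivity or complete intersection hypothesis is made. If the mixed ideal of $S$ is reduced at $P$, then $e(P)$ is the limit degree of $P$ times the Hilbert--Kunz multiplicity of the component $P$ along $\sigma^{-1}(P)$. The main step is Lemma~\ref{lem:separation}: in computing the rank of a linear system, $x$ and $x^{q}$ may be treated as independent variables, with a relative error $O(q^{-1/2})$. Its proof uses Wronskians of Hasse derivatives in the spirit of the methods of Stepanov--Bombieri \cite{Bombieri} and St\"ohr--Voloch \cite{StV} for curves, together with a truncation argument familiar from amenable algebras \cite{Elek}.

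\section{Background information}

A {\em difference ring}, or $\sigma$-ring, is a commutative ring with an endomorphism $\sigma$, which we do not require to be injective. A difference field $K$ is {\em inversive} if $\sigma(K)=K$. We write $y=(y^{(1)},\dots,y^{(n)})$ for a tuple of difference indeterminates and $y_{j}$ for $\sigma^{j}(y)$, so that $K\{y\}=K[y_{0},y_{1},\dots]$. If $Z$ is a scheme over $K$, then $Z^{\sigma}$ is obtained by applying $\sigma$ to the coefficients of its equations.

A $\sigma$-ideal $I$ is {\em mixed} (well-mixed in \cite{Hrushovski}) if $ab\in I$ implies $a\sigma(b)\in I$. The smallest mixed ideal containing a set $S$ is denoted by $\langle S\rangle$. By \cite[Lemma 3.1]{Levin}, each of its elements is obtained from $S$ by finitely many steps of ``shuffling''. Every minimal prime $P$ of a mixed ideal $I$ is a $\sigma$-ideal. Indeed, for $a\in P$ one has $ba^{m}\in I$ for some $m$ and some $b\notin P$, whence $b\sigma(a)^{m}\in I$. The theorem of Li and Wang \cite[Theorem 1.1]{LW} states that radical mixed ideals of $K\{y\}$ satisfy the ascending chain condition. Consequently, a mixed ideal has only finitely many minimal primes.

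The {\em total dimension} of a prime $\sigma$-ideal $P$ is the transcendence degree of $K\{y\}/P$ over $K$. If $\langle S\rangle$ is a proper ideal, the total dimension of $S$ is the largest total dimension of a prime $\sigma$-ideal containing $S$. The {\em reflexive closure} of $P$ is $P^{*}=\bigcup_{j}\sigma^{-j}(P)$, and $P$ is {\em reflexive} if $P=P^{*}$. Suppose that $P$ has finite total dimension. Then the degrees $[K(y_{0},\dots,y_{N}):K(y_{0},\dots,y_{N-1})]$, computed in the fraction field of $K\{y\}/P^{*}$, are eventually finite and constant \cite{Cohn}. Their eventual value is the {\em limit degree} $\ld(P)$.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $q$ is a power of $p$, and $\varphi(a)=a^{q}$. Let $K_{0}$ be a finitely generated $\sigma$-subring of $K$. A {\em Frobenius specialization} of $K_{0}$ is a homomorphism $h:K_{0}\to k$ with $h\sigma=\varphi h$. Such homomorphisms exist with arbitrarily large $q$ \cite{Hrushovski}. The rule $y_{j}\mapsto y^{q^{j}}$ extends $h$ to a difference homomorphism $K_{0}\{y\}\to(k[y],\varphi)$. For $S\subseteq K_{0}\{y\}$ we put
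$$\lambda(S,h)=\dim_{k}k[y]/(h(S)).$$
This is the length of the Frobenius reduction of $S$. Every ideal of $(k[y],\varphi)$ is mixed, so the ideal $(h(S))$ contains the image of the mixed ideal generated by $S$ in $K_{0}\{y\}$.

For a Noetherian local domain $(\mathcal O,\mathfrak m)$ of characteristic $p$, let $\mathfrak m^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $\mathfrak m$. By \cite{Monsky}, there is a number $\eHK(\mathcal O)$, the {\em Hilbert--Kunz multiplicity}, such that
\begin{equation}\label{eq:monsky}
\lim_{q\to\infty}q^{-\dim\mathcal O}\length\big(M/\mathfrak m^{[q]}M\big)=\rank(M)\,\eHK(\mathcal O)
\end{equation}
for every finitely generated $\mathcal O$-module $M$. We also need the version for modules of finite length \cite{Seibert}. Let $R$ be an affine domain of dimension $d$ over $k$, and let $E$ be the cokernel of a matrix $M$ over $R$. Let $M^{[q]}$ be the matrix of the $q$-th powers of the entries of $M$, and $E^{[q]}$ its cokernel. Then $E\mapsto E^{[q]}$ is the base change along $\varphi:R\to R$, so it is a right exact functor. If $E$ has finite length, one sets
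$$\eHK(E)=\lim_{q\to\infty}q^{-d}\dim_{k}E^{[q]}.$$

Finally, we fix the meaning of uniformity. The {\em complexity} of an affine $k$-algebra $B$, given by generators (the {\em coordinates}) and relations, is the maximum of the number of generators and the degrees of the relations. A quantity is {\em bounded} if it has a bound that depends only on the complexity of the data, and not on $k$, $p$ or $q$. The symbol $O(\,\cdot\,)$ and the words ``for large $q$'' are understood in the same sense. Let $B_{\leq m}$ be the image in $B$ of the polynomials of degree at most $m$, and let $H_{B}(m)=\dim_{k}B_{\leq m}$. Only finitely many functions $H_{B}$ occur in a given complexity. Hence, if $\dim B\leq d$ and $d\geq1$, then for $m\geq 1$
\begin{equation}\label{eq:hilbert}
H_{B}(m)=\frac{m^{d}}{d!}\sum_{Z}\length(B_{\zeta})\deg Z+O(m^{d-1}),
\end{equation}
where $Z$ runs over the $d$-dimensional components of $\Spec B$ and $\zeta$ is the generic point of $Z$.

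We use freely that primary components, elimination ideals, solutions of linear systems, separable Noether normalizations and coefficient fields of the rings $B_{\zeta}$ can be given by polynomials of bounded degree. Bounds of this kind are standard (see \cite{vdDS} and \cite[\S\S 8--9]{EGA}), and all of them are obtained in the same way. The data of a given complexity are the geometric fibres of a family over a scheme of finite type over $\mathbb Z$. A construction made over a geometric generic point spreads out to the geometric fibres over a nonempty open set, and one concludes by Noetherian induction.

\section{The main result}

In the first two lemmas, $R$ is an affine domain of dimension $d\geq1$ over $k$, with coordinates $x_{i}$ and fraction field $F$. Unadorned tensor products are taken over $k$.

\begin{lemma}\label{lem:wronskian}
There is a bounded integer $C$ with the following property. Let $\ell\geq1$, $C\ell<q$ and $H=H_{R}(\ell)$. Then there are $k$-linear maps $D_{1},\dots,D_{H}:R\to R$ such that
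\begin{enumerate}
\item[(i)] $D_{i}(g^{q}f)=g^{q}D_{i}(f)$ for all $f,g\in R$;
\item[(ii)] $D_{i}(R_{\leq m})\subseteq R_{\leq m+C\ell}$ for all $m$;
\item[(iii)] the linear map
$$\Theta:R_{\leq\ell}\otimes R\to R^{H},\qquad a\otimes f\mapsto\big(aD_{1}(f),\dots,aD_{H}(f)\big),$$
is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a separating transcendence basis $t=(t_{1},\dots,t_{d})$ of $F$ among the coordinates, and let $u=(u_{1},\dots,u_{d})$ be new variables. By Hensel's lemma there is a unique $k$-homomorphism
$$\tau:F\to F[[u]],\qquad \tau(f)=\sum_{\alpha}\partial_{\alpha}(f)u^{\alpha},$$
with $\partial_{0}(f)=f$ and $\tau(t)=t+u$. Since $\tau(g^{q})\equiv g^{q}$ modulo $(u_{1}^{q},\dots,u_{d}^{q})$, the map $\partial_{\alpha}$ commutes with multiplication by $q$-th powers whenever $|\alpha|<q$.

We first bound degrees by Eisenstein's argument. Let $f_{i}(t,x_{i})=0$ be the irreducible relation between $t$ and $x_{i}$, let $\Delta_{i}\in R\setminus\{0\}$ be its derivative with respect to the last variable, and let $\Delta=\prod_{i}\Delta_{i}$. Substitute $u=\Delta^{2}v$ and write $\tau(x_{i})=x_{i}+\Delta w$, where $w\in F[[v]]$ has no constant term. Expanding $f_{i}(t+\Delta^{2}v,\,x_{i}+\Delta w)=0$ and dividing by $\Delta_{i}\Delta$, we get a finite sum
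$$w=\sum_{2|\beta|+j\geq2}c_{\beta j}\,v^{\beta}w^{j},\qquad c_{\beta j}\in R_{\leq C_{1}},$$
with $C_{1}$ bounded. By induction on $|\alpha|$, the coefficient of $v^{\alpha}$ in $w$ lies in $R_{\leq C_{1}(2|\alpha|-1)}$. Indeed, the term with indices $\beta,j$ contributes elements of degree at most $C_{1}(1+2|\alpha|-2|\beta|-j)$. As $\tau$ is multiplicative, there is a bounded $C_{2}$ such that
\begin{equation}\label{eq:eisenstein}
\Delta^{2|\alpha|}\partial_{\alpha}(R_{\leq m})\subseteq R_{\leq m+C_{2}|\alpha|}\qquad\text{for all }\alpha\text{ and }m.
\end{equation}

Now consider the homomorphisms $\varepsilon_{1},\varepsilon_{2}:R\otimes F\to F[[u]]$ given by
$$\varepsilon_{1}(a\otimes f)=\tau(a)f,\qquad\varepsilon_{2}(a\otimes f)=a\tau(f).$$
The ring $R\otimes F$ is a domain, because $k$ is algebraically closed. Its spectrum is smooth at the $F$-point $a\otimes f\mapsto af$, and $\varepsilon_{1}$ is the Taylor expansion at this point. Hence $\varepsilon_{1}$ is injective and $F$-linear. Order the exponents by total degree and then lexicographically, and call the least exponent occurring in a nonzero series its {\em initial exponent}. The $F$-space $\varepsilon_{1}(R_{\leq\ell}\otimes F)$ has dimension $H$, so its nonzero elements have exactly $H$ different initial exponents $\alpha_{1},\dots,\alpha_{H}$. The multiplicity of a hypersurface section at a point does not exceed its degree, so $|\alpha_{i}|\leq\ell\deg(\Spec R)$ by B\'ezout's theorem. Put
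$$D_{i}=\Delta^{2|\alpha_{i}|}\partial_{\alpha_{i}}.$$
By \eqref{eq:eisenstein}, these maps preserve $R$ and satisfy (i) and (ii) for a suitable bounded $C$.

To prove (iii), define an endomorphism $\iota$ of the ring $F[[u]]$ by
$$\iota\Big(\sum c_{\alpha}u^{\alpha}\Big)=\sum\tau(c_{\alpha})(-u)^{\alpha}.$$
It preserves initial exponents. The homomorphism $\iota\tau$ fixes $t$ and is congruent modulo $(u)$ to the inclusion $F\subseteq F[[u]]$, so it equals this inclusion. Therefore $\iota\varepsilon_{1}=\varepsilon_{2}$. It follows that for $0\neq G\in R_{\leq\ell}\otimes R$ the series $\varepsilon_{2}(G)$ has initial exponent $\alpha_{i}$ for some $i$. The $i$-th coordinate of $\Theta(G)$ is $\Delta^{2|\alpha_{i}|}$ times the coefficient of $u^{\alpha_{i}}$ in $\varepsilon_{2}(G)$, so it is nonzero.
\end{proof}

\begin{lemma}\label{lem:separation}
Let $M_{j}$ be finitely many $b\times a$ matrices over $R$ with entries of bounded degree, where $a$ is bounded, and let $g_{j}\in R$. Consider the maps
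$$T=\sum_{j}g_{j}^{q}M_{j}:R^{a}\to R^{b},\qquad T'=\sum_{j}M_{j}\otimes g_{j}^{q}:(F\otimes R)^{a}\to(F\otimes R)^{b}.$$
If $U=R_{\leq m_{1}}\oplus\dots\oplus R_{\leq m_{a}}$ with all $m_{i}=O(q)$, then
$$\dim_{k}T(U)=\dim_{F}T'(F\otimes U)+O\big(q^{d-1/2}\big).$$
\end{lemma}

\begin{proof}
Let $c$ bound the degrees of the entries of the $M_{j}$, and let $\ell=\lfloor\sqrt q\rfloor$. We may assume that $q$ is large, so that $\ell>c$ and Lemma~\ref{lem:wronskian} applies. Put
$$U^{-}=R_{\leq\ell-c}\otimes U,\qquad U^{+}=\bigoplus_{i}R_{\leq m_{i}+C\ell},\qquad\theta=H_{R}(\ell-c)/H,$$
and let $\rho'=\dim_{F}T'(F\otimes U)$ and $\rho^{+}=\dim_{k}T(U^{+})$.

With respect to $k$-bases of $U$ and $R^{b}$, the restriction of $T'$ to $F\otimes U$ is a matrix of rank $\rho'$ with entries in $R_{\leq c}\subseteq F$. Therefore
\begin{equation}\label{eq:folner}
\theta H\rho'\leq\dim_{k}T'(U^{-})\leq H\rho'.
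\end{equation}
For the first inequality, multiply $\rho'$ independent columns by the elements of $R_{\leq\ell-c}$. For the second, choose $\rho'$ rows such that the corresponding projection is injective on the column space. This projection embeds $T'(U^{-})$ in $(R_{\leq\ell})^{\rho'}$.

Apply $\Theta$ to each coordinate. By (ii), it maps $U^{-}$ into $(U^{+})^{H}$. By (i), we have $\Theta T'=T^{\oplus H}\Theta$ on $U^{-}$. By (iii), it therefore embeds the image of $T'|_{U^{-}}$ in the sum of $H$ copies of the image of $T|_{U^{+}}$, and it does the same for the kernels. Together with \eqref{eq:folner}, these two embeddings give
$$\theta\rho'\leq\rho^{+}\qquad\text{and}\qquad\theta\dim U-\rho'\leq\dim U^{+}-\rho^{+}.$$
By \eqref{eq:hilbert}, $\theta=1-O(1/\ell)$, $\rho'\leq\dim U=O(q^{d})$, and $\dim U^{+}-\dim U=O(\ell q^{d-1})$. Hence $\rho'$ and $\dim T(U)$ both differ from $\rho^{+}$ by $O(q^{d}/\ell+\ell q^{d-1})=O(q^{d-1/2})$.
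\end{proof}

\smallskip

We now fix integers $N\geq1$ and $0\leq d\leq N$, and an algebra
$$B=k[y_{0},\dots,y_{N}]/\mathfrak b,\qquad\dim B\leq d.$$
The scheme $X=\Spec B$ may be reducible and nonreduced. Let $\xi=(y_{0},\dots,y_{N-1})$ and $\eta=(y_{1},\dots,y_{N})$. These tuples have $s=nN$ entries, which we denote by $\xi_{i}$ and $\eta_{i}$. Put
$$J=\sum_{i=1}^{s}(\xi_{i}^{q}-\eta_{i})B,\qquad J(m)=\sum_{i=1}^{s}(\xi_{i}^{q}-\eta_{i})B_{\leq m},\qquad\lambda_{q}(X)=\dim_{k}B/J.$$
Thus $\lambda_{q}(X)$ is the length of the scheme defined by the condition $(y,y^{q},\dots,y^{q^{N}})\in X$. The next lemma shows that this length can be computed in degrees $O(q)$, which is the range of Lemma~\ref{lem:separation}.

\begin{lemma}\label{lem:linear}
For large $q$, the map $B_{\leq(s+1)q}\to B/J$ is surjective, and
$$J\cap B_{\leq m}\subseteq J\big(m+(s+1)q\big)\qquad\text{for all }m.$$
\end{lemma}

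\begin{proof}
Let $\pi:k[y_{0},\dots,y_{N}]\to k[y]$ send $y_{j}$ to $y^{q^{j}}$. Writing exponents in base $q$, we see that a polynomial of degree at most $aq^{N}$ has a preimage under $\pi$ of degree at most $a+sq$. The polynomials $\xi_{i}^{q}-\eta_{i}$ generate $\ker\pi$. Their leading terms are pairwise coprime, so they form a Gr\"obner basis for any order that refines the degree.

Since $\dim B\leq N$, for each $i$ the ideal $\mathfrak b$ contains a nonzero polynomial $w_{i}$ of bounded degree in the $N+1$ variables $y^{(i)}_{0},\dots,y^{(i)}_{N}$. Let $c$ bound the degrees of the $w_{i}$ and of generators $f_{j}$ of $\mathfrak b$, and let $q>(n+2)c$. Then $\pi(w_{i})$ is a nonzero polynomial in $y^{(i)}$ alone, of degree at most $cq^{N}$. Hence $B/J=k[y]/(\pi(f_{j}))$ is spanned by monomials of degree at most $ncq^{N}$. This gives the first assertion.

Let $f$ be a polynomial of degree at most $m$ whose image in $B$ lies in $J$. Express $\pi(f)$ through the $\pi(f_{j})$ and reduce the coefficients modulo the $\pi(w_{i})$. Since the $\pi(w_{i})$ also form a Gr\"obner basis, we obtain
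$$\pi(f)=\sum_{j}a_{j}\pi(f_{j})+\sum_{i}b_{i}\pi(w_{i}),$$
where all $a_{j}$ and $b_{i}$ have degree at most $(m+(n+1)c)q^{N}$. Choose preimages $\tilde a_{j}$, $\tilde b_{i}$ as above. The polynomial $f-\sum\tilde a_{j}f_{j}-\sum\tilde b_{i}w_{i}$ lies in $\ker\pi$ and has degree at most $m+(s+1)q$. It remains to divide it by the $\xi_{i}^{q}-\eta_{i}$.
\end{proof}

We need similar bounds for Frobenius powers of modules. Part (b) of the following lemma is a known type of uniform convergence statement, and we follow the discriminant argument of \cite{HH, Tucker, Smirnov}.

\begin{lemma}\label{lem:HK}
Let $R$ be an affine domain of dimension $d\geq1$ over $k$. Let $M$ be a matrix over $R$ with $r$ rows, of bounded size and degree, whose cokernel $E$ has finite length.
\begin{enumerate}
\item[(a)] There is a bounded $L$ such that $(R_{\leq Lq})^{r}$ maps onto $E^{[q]}$, and every vector of degree at most $m$ in the image of $M^{[q]}$ is the image of a vector of degree at most $m+Lq$.
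\item[(b)] $\dim E^{[q]}=\eHK(E)q^{d}+O(q^{d-1})$. If $E\neq0$, then $1\leq\eHK(E)=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each coordinate $x_{i}$ there are a monic polynomial $\chi_{i}\in k[x_{i}]$ and a matrix $N_{i}$, both of bounded degree, such that $\chi_{i}I=MN_{i}$. Then $\chi_{i}^{q}I=M^{[q]}N_{i}^{[q]}$, which gives the first assertion. For the second, lift a relation $f=M^{[q]}a$ to the polynomial ring, where it reads $f=M^{[q]}a+\sum_{j}f_{j}b_{j}$ with $f_{j}$ the defining relations of $R$. Reduce the vectors $a$ and $b_{j}$ modulo the $\chi_{i}^{q}$. The two sides now differ by a vector of degree at most $m+O(q)$ with entries in the ideal of the $\chi_{i}^{q}$. Divide this vector by the Gr\"obner basis $\{\chi_{i}^{q}\}$, and replace $\chi_{i}^{q}I$ by $M^{[q]}N_{i}^{[q]}$.

(b) Let $R_{0}\subseteq R$ be a separable Noether normalization. Let $c\neq0$ be the discriminant of a basis of $\Frac R$ over $\Frac R_{0}$ consisting of elements of $R$ of bounded degree. For every power $q'$ of $p$, the ring $G=R[R_{0}^{1/q'}]$ is a free $R$-module of rank $q'^{\,d}$, and $cR^{1/q'}\subseteq G\subseteq R^{1/q'}$ (see \cite[Section 6]{HH}). The cokernels of these two inclusions are annihilated by $c$ and generated by $O(q'^{\,d})$ elements. Tensoring with $E^{[q]}$ over $R$, we get
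$$\big|\dim E^{[qq']}-q'^{\,d}\dim E^{[q]}\big|\leq O(q'^{\,d})\dim\big(E^{[q]}/cE^{[q]}\big)=O(q'^{\,d}q^{d-1}).$$
The last step follows from (a), since $\dim R/cR<d$. Thus the limit $\eHK(E)$ exists, and the estimate follows on letting $q'\to\infty$. The limit is bounded by (a). If $E\neq0$, then $E$ maps onto $R/\mathfrak m$ for a maximal ideal $\mathfrak m$, and
\begin{equation}\label{eq:kunz}
\dim_{k}R/\mathfrak m^{[q]}\geq q^{d},
\end{equation}
because the left side is the dimension of a fibre of the $R$-module $R^{1/q}$, which has rank $q^{d}$.
\end{proof}

\smallskip

Let us define the local contributions to $\lambda_{q}(X)$. Let $Z$ be a $d$-dimensional component of $X$ with its reduced structure. Let $\zeta$ be its generic point, $R=k[Z]$, $F=k(Z)$, and let $\Omega$ be an algebraic closure of $F$. The Artinian local ring $\Lambda=B_{\zeta}$ has a coefficient field containing $k$, which we identify with $F$. After choosing a basis, we have $\Lambda=F^{r}$, where $r=\length\Lambda$, and multiplication by $\eta_{i}$ is given by an $r\times r$ matrix $Y_{i}$ over $F$. We make these choices with bounded degrees and independently of $q$. Put
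$$Q_{Z}=(\Lambda\otimes R)\big/\big(1\otimes\xi_{i}^{q}-\eta_{i}\otimes1:\ 1\leq i\leq s\big).$$
This ring is defined by the same equations as $B/J$, but their two sides have been placed in different tensor factors. Further, let $E_{Z}$ be the cokernel of the $r\times rs$ matrix
\begin{equation}\label{eq:matrix}
\big(\xi_{1}I-Y_{1}^{1/q}\ \big|\ \cdots\ \big|\ \xi_{s}I-Y_{s}^{1/q}\big)
\end{equation}
over the affine $\Omega$-domain $\Omega\otimes R$. Here $\xi_{i}\in R$, and the roots are taken entrywise in $\Omega$. By construction,
\begin{equation}\label{eq:EQ}
E_{Z}^{[q]}=\Omega\otimes_{F}Q_{Z}.
\end{equation}
The matrices $Y_{i}-\eta_{i}(\zeta)I$ commute and are nilpotent. Hence the support of $E_{Z}$ is
\begin{equation}\label{eq:support}
\{z\in Z(\Omega):\ \xi(z)^{q}=\eta(\zeta)\}.
\end{equation}

\begin{theorem}\label{thm:geometric}
Let $X$ be a closed subscheme of $(\mathbb A^{n}_{k})^{N+1}$ with $\dim X\leq d\leq N$ and $N\geq1$. For large $q$, all the modules $E_{Z}$ have finite length, and
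$$\lambda_{q}(X)=\sum_{Z}\dim_{k(Z)}Q_{Z}+O\big(q^{d-1/2}\big)=\Big(\sum_{Z}\eHK(E_{Z})\Big)q^{d}+O\big(q^{d-1/2}\big),$$
where $Z$ runs over the $d$-dimensional components of $X$. The threshold for $q$ and the implied constants depend only on the complexity of $X$.
\end{theorem}

\begin{proof}
If $q\geq r$, then $\xi_{i}^{q}$ acts on $\Lambda=F^{r}$ as the scalar $\xi_{i}(\zeta)^{q}$. For $d=0$ this gives $B/J=\bigoplus_{Z}Q_{Z}$, and the theorem follows from \eqref{eq:EQ}. Let $d\geq1$.

For $m\leq m'$, let $J_{Z}(m')=\sum_{i}(1\otimes\xi_{i}^{q}-\eta_{i}\otimes1)(\Lambda\otimes R_{\leq m'})$, and put
$$a(m,m')=\dim_{k}\frac{B_{\leq m}+J(m')}{J(m')},\qquad a_{Z}(m,m')=\dim_{F}\frac{\Lambda\otimes R_{\leq m}+J_{Z}(m')}{J_{Z}(m')}.$$
We claim that, for $m'=O(q)$,
\begin{equation}\label{eq:compare}
a(m,m')=\sum_{Z}a_{Z}(m,m')+O\big(q^{d-1/2}\big).
\end{equation}
For $\epsilon=0,1$, consider the expression
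$$\Psi_{\epsilon}(f_{0},\dots,f_{s})=\epsilon f_{0}+\sum_{i=1}^{s}(\xi_{i}^{q}-\eta_{i})f_{i},$$
where $f_{0}$ has degree at most $m$ and $f_{1},\dots,f_{s}$ have degree at most $m'$. Each of the numbers $a$, $a_{Z}$ is the difference $\rank\Psi_{1}-\rank\Psi_{0}$, computed in $B$ or in $\Lambda\otimes R$, respectively. So it suffices to compare these ranks.

In $\Lambda$, each coordinate is the sum of an element of the coefficient field and an element of the maximal ideal, and the $r$-th power of that ideal is zero. By Taylor's formula, there are $0\neq g\in R$ and a bounded $c$ such that, for every $m$, the image of $B_{\leq m}$ in $\Lambda=F^{r}$ lies in
$$\Lambda_{Z}(m)=g^{-1}(R_{\leq m+c})^{r}.$$
Let $\beta:B\to\bigoplus_{Z}B_{\zeta}$ be the natural map. Apply \eqref{eq:hilbert} to $B$, to $\beta(B)$ and to the rings $R$. It shows that for $m=O(q)$ the kernel and the cokernel of
$$\beta:B_{\leq m}\to\bigoplus_{Z}\Lambda_{Z}(m)$$
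have dimension $O(q^{d-1})$. The map $\beta$ commutes with $\Psi_{\epsilon}$, and the values of $\Psi_{\epsilon}$ lie in $B_{\leq m'+q}$. Hence, up to $O(q^{d-1})$, the rank of $\Psi_{\epsilon}$ in $B$ is the sum over $Z$ of its ranks on $\Lambda_{Z}(m)\oplus\Lambda_{Z}(m')^{s}$.

On $\Lambda^{s+1}$, the map $\Psi_{\epsilon}$ is $F$-linear with matrix $(\epsilon I\mid\xi_{1}^{q}I-Y_{1}\mid\dots\mid\xi_{s}^{q}I-Y_{s})$. The rank does not change if we drop the factor $g^{-1}$ and multiply this matrix by a common denominator of the entries of the $Y_{i}$. We then have a map $T$ as in Lemma~\ref{lem:separation}, the elements $g_{j}$ being $1,\xi_{1},\dots,\xi_{s}$. The corresponding map $T'$ is a nonzero $F$-multiple of $\Psi_{\epsilon}$ computed in $\Lambda\otimes R$. Passing from $m+c$, $m'+c$ back to $m$, $m'$ changes its rank by $O(q^{d-1})$. Thus \eqref{eq:compare} follows from Lemma~\ref{lem:separation}.

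From now on take $m=Lq$ and $m'=2Lq$, where $L\geq s+1$ is a bounded integer. By Lemma~\ref{lem:linear},
$$a(m,m')=\lambda_{q}(X)\leq H_{B}\big((s+1)q\big)\leq C_{0}q^{d},$$
where the bounded integer $C_{0}$ does not depend on $L$.

Suppose that some $E_{Z}$ has infinite support. Then it maps onto the sum $E_{0}$ of the residue fields at $C_{0}+1$ distinct closed points. By \eqref{eq:EQ} and \eqref{eq:kunz}, the module $\Omega\otimes_{F}Q_{Z}$ has the quotient $E_{0}^{[q]}$, of dimension at least $(C_{0}+1)q^{d}$. Each coordinate satisfies a monic equation of degree $(C_{0}+1)q$ on this quotient. So, for a sufficiently large bounded $L$, the quotient is spanned by the image of $\Lambda\otimes R_{\leq m}$. Then $a_{Z}(m,m')\geq(C_{0}+1)q^{d}$, which contradicts \eqref{eq:compare} for large $q$.

Thus every $E_{Z}$ has finite length, and Lemma~\ref{lem:HK} applies over the field $\Omega$ to the matrix \eqref{eq:matrix}. By part (a), $a_{Z}(m,m')=\dim_{F}Q_{Z}$ for a sufficiently large bounded $L$. Now \eqref{eq:compare} is the first formula of the theorem. The second one follows from part (b) and \eqref{eq:EQ}.
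\end{proof}

\smallskip

We return to difference equations. Let $K$ be an algebraically closed inversive difference field of any characteristic, and let $P\subseteq K\{y\}$ be a prime $\sigma$-ideal of finite total dimension. Let $A=K\{y\}/P$, and let $A_{N}$ be the image of $K[y_{0},\dots,y_{N}]$ in $A$. Put
$$Z(P)=\Spec A_{N},\qquad V(P)=\Spec A_{N-1},$$
and let $W(P)\subseteq V(P)$ be the subvariety defined by the prime ideal $A_{N-1}\cap\ker\sigma$. Thus $W(P)$ corresponds to $\sigma^{-1}(P)$, and $W(P)=V(P)$ when $P$ is reflexive. The closure of $\eta(Z(P))$ is $W(P)^{\sigma}$.

\begin{lemma}\label{lem:prime}
For all sufficiently large $N$, the morphism $\xi:Z(P)\to V(P)$ is dominant of degree $\ld(P)$, and it is finite over a neighbourhood of the generic point of $W(P)$.
\end{lemma}

\begin{proof}
The kernels of the powers of $\sigma$ form an ascending chain of prime ideals of $A$. As $A$ has finite transcendence degree, the chain stabilizes at some $\ker\sigma^{j}=P^{*}/P$. Choose $M$ such that $A/\ker\sigma^{j}$ is algebraic over the image of $A_{M-1}$. For each $i$ there is a polynomial over $A_{M-1}$ whose value at $y_{M}^{(i)}$ lies in $\ker\sigma^{j}$ and whose leading coefficient does not. Applying $\sigma^{N-M}$, where $N\geq M+j$, we obtain an equation for $y_{N}^{(i)}$ over $A_{N-1}$ with leading coefficient outside $\ker\sigma$. This proves the finiteness.

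Let $L_{N}=K(y_{j},\dots,y_{N})\subseteq\Frac A$ and $L_{\infty}=\bigcup_{N}L_{N}$. Since $\sigma^{j}$ identifies $K\{y\}/P^{*}$ with $\sigma^{j}(A)$, we have $[L_{N}:L_{N-1}]=\ld(P)$ for large $N$. The ideal of relations of $(y_{0},\dots,y_{j-1})$ over $L_{\infty}$ is defined over $L_{N-1}$ for large $N$. Then $\Frac A_{N-1}=L_{N-1}(y_{0},\dots,y_{j-1})$ is linearly disjoint from $L_{N}$ over $L_{N-1}$. Hence $[\Frac A_{N}:\Frac A_{N-1}]=\ld(P)$.
\end{proof}

Let $S\subseteq K\{y\}$ be a finite set of finite total dimension $d$, and let $\mathcal P$ be the set of prime $\sigma$-ideals of total dimension $d$ containing $S$. These ideals are minimal primes of $\langle S\rangle$, so $\mathcal P$ is finite and nonempty. Fix $N>d$, at least as large as the orders of the elements of $S$, such that Lemma~\ref{lem:prime} holds for all $P\in\mathcal P$ and the varieties $Z(P)$ are distinct and have dimension $d$. Put
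$$X=\Spec K[y_{0},\dots,y_{N}]\big/\big(\langle S\rangle\cap K[y_{0},\dots,y_{N}]\big).$$
A minimal prime of a subring is the contraction of a minimal prime of the ring. Hence $\dim X=d$, and the $d$-dimensional components of $X$ are the $Z(P)$, $P\in\mathcal P$. It is for this step that we pass from $S$ to its mixed ideal.

Fix equations for all these schemes. Let $K_{0}\subseteq K$ be a finitely generated $\sigma$-subring containing their coefficients and those of $S$, and let the subscript $h$ denote the result of a Frobenius specialization $h$ of $K_{0}$. If $K_{0}$ is sufficiently large, then any finitely many given constructible properties of these schemes and of the morphisms between them hold for every $h$ \cite[\S 9]{EGA}. In particular, $X_{h}$ has dimension $d$, and its $d$-dimensional components are the distinct integral schemes $Z(P)_{h}$. We define
$$e_{h}(P)=\eHK\big(E_{Z(P)_{h}}\big).$$

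\begin{theorem}\label{thm:main}
Let $K$ be an algebraically closed inversive difference field, and let $S\subseteq K\{y\}$ be a finite set of finite total dimension $d$. There are a finitely generated $\sigma$-subring $K_{0}\subseteq K$ and a constant $C$ such that, for every Frobenius specialization $h$ of $K_{0}$ with $q>C$,
$$\Big|\lambda(S,h)-q^{d}\sum_{P\in\mathcal P}e_{h}(P)\Big|\leq Cq^{d-1/2},$$
and $1\leq e_{h}(P)\leq C$ for all $P\in\mathcal P$. If the localization of $K\{y\}/\langle S\rangle$ at $P$ is reduced, then
\begin{equation}\label{eq:reduced}
e_{h}(P)=\ld(P)\cdot\eHK\big(\mathcal O_{V(P)_{h},\,W(P)_{h}}\big).
\end{equation}
\end{theorem}

\begin{proof}
The equations of $X$ are obtained from $S$ by finitely many steps of shuffling. Therefore, for sufficiently large $K_{0}$, they lie in the mixed ideal generated by $S$ in $K_{0}\{y\}$. Conversely, we may assume that $S$ lies in the ideal that they generate over $K_{0}$. Then $\lambda(S,h)=\lambda_{q}(X_{h})$. The complexity of $X_{h}$ is bounded independently of $h$, so the estimate and the upper bound for $e_{h}(P)$ follow from Theorem~\ref{thm:geometric} and Lemma~\ref{lem:HK}. (For $d=0$ one simply has $e_{h}(P)=\dim E_{Z(P)_{h}}$.)

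Fix $P\in\mathcal P$, and write $Z$, $V$, $W$ for the associated varieties. The tuple $(y_{1},\dots,y_{N+1})$ is a point of $Z^{\sigma}$ over $\Frac A$, and $\xi$ maps it to the image under $\eta$ of the generic point $(y_{0},\dots,y_{N})$ of $Z$. Since $\xi(Z^{\sigma})$ is constructible, it contains $\eta(Z^{\circ})$ for a dense open set $Z^{\circ}\subseteq Z$. We may assume that this remains true after specialization. As $(Z^{\sigma})_{h}=(Z_{h})^{\varphi}$, the set \eqref{eq:support} for $Z_{h}$ is nonempty. Hence $E_{Z_{h}}\neq0$ and $e_{h}(P)\geq1$.

Now suppose that $K\{y\}/\langle S\rangle$ is reduced at $P$. A prime of this ring over the generic point $\zeta$ of $Z$ has a residue field of transcendence degree at least $d$. It is therefore minimal, belongs to $\mathcal P$, and equals $P$ by the choice of $N$. It follows that $\mathcal O_{X,\zeta}$ embeds in the localization at $P$, so $X$ is reduced at $\zeta$. Enlarging $K_{0}$, we may assume that $X_{h}$ is reduced at the generic point $\zeta_{h}$ of $Z_{h}$, that $V_{h}$ and $W_{h}$ are integral, that $\eta(Z_{h})$ is dense in $(W_{h})^{\varphi}$, and that the conclusion of Lemma~\ref{lem:prime} holds for $\xi:Z_{h}\to V_{h}$.

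Let $R=k[Z_{h}]$, and let $\mathfrak p\subseteq k[V_{h}]$ be the ideal of $W_{h}$, with local ring $\mathcal O$ and residue field $\kappa$. The point $w=\eta(\zeta_{h})^{1/q}$ is a generic point of $W_{h}$ over $k$. Since $r=1$, for every power $q'$ of $p$ we have
$$E_{Z_{h}}^{[q']}=(\Omega\otimes R)\big/\big(\xi_{i}^{q'}-w_{i}^{q'}\big)=\Omega\otimes_{k[\xi^{q'}]}R.$$
Here $k[\xi^{q'}]$ is the subring of $q'$-th powers in $k[V_{h}]$. It maps to $\Omega$ by $f^{q'}\mapsto f(w)^{q'}$, and the fraction field of the image is $\kappa^{q'}$. Since $[\kappa:\kappa^{q'}]=q'^{\,\dim W_{h}}$, we get
\begin{equation}\label{eq:fibre}
\dim_{\Omega}E_{Z_{h}}^{[q']}=q'^{\,\dim W_{h}}\,\length_{\mathcal O}\big(R_{\mathfrak p}/\mathfrak p^{[q']}R_{\mathfrak p}\big).
\end{equation}
Now $R_{\mathfrak p}$ is a finitely generated $\mathcal O$-module of rank $\ld(P)$, and $\dim\mathcal O=d-\dim W_{h}$. Thus \eqref{eq:reduced} follows from \eqref{eq:monsky}.
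\end{proof}

\section{Final remarks}

Theorem~\ref{thm:main} shows, in particular, that $\log\lambda(S,h)/\log q$ tends to the total dimension of $S$. Every prime difference ideal of that dimension contributes to the main term, although a nonreflexive one need not affect the number of points. Over the prime field, the main term takes the following simple form.

\begin{corollary}
Let $S\subseteq\mathbb F_{p}\{y\}$ be a finite set of finite total dimension $d$. There is a periodic function $c:\mathbb N\to\mathbb R_{\geq0}$, not identically zero, such that for $q=p^{e}\to\infty$
$$\dim_{\mathbb F_{p}}\mathbb F_{p}[y]\big/\big(f(y,y^{q},y^{q^{2}},\dots):f\in S\big)=c(e)\,q^{d}+O\big(q^{d-1/2}\big).$$
\end{corollary}

\begin{proof}
Define $X$ over $\mathbb F_{p}$ as before, with $N$ large, and apply Theorem~\ref{thm:geometric} over $k=\overline{\mathbb F}_{p}$. Put $c(e)=\sum_{Z}\eHK(E_{Z})$ for large $e$. If $Z$ is defined over $\mathbb F_{p^{m}}$, then raising the coefficients to the power $p^{m}$ is an automorphism of $\Omega\otimes k[Z]$. It takes the matrix \eqref{eq:matrix} for $qp^{m}$ to the matrix for $q$. Hence $c$ is periodic.

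Let $P\supseteq S$ be a prime $\sigma$-ideal of total dimension $d$. Over an algebraic closure of its residue field, $(y_{0},\dots,y_{N})$ is a generic point of a geometric component $Z$ of the $\mathbb F_{p}$-scheme $\Spec A_{N}$, and $(y_{1},\dots,y_{N+1})$ lies on some geometric component of the same scheme. The latter component is $Z^{\varphi}$ for all $e$ in a residue class. For these $e$ the set \eqref{eq:support} is nonempty, so $c(e)\geq1$.
\end{proof}

The next statement makes no reference to difference algebra. For the identity map it is the Lang--Weil estimate \cite{LangWeil}. For a constant map its left side is the Hilbert--Kunz function.

\begin{corollary}
Let $V$ be an integral affine variety of dimension $d$ over $\overline{\mathbb F}_{p}$ and $f:V\to V$ a morphism, both defined over $\mathbb F_{q_{0}}$. Let $W$ be the closure of $f(V)$. As $q\to\infty$ through the powers of $q_{0}$,
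$$\length\{x\in V:\ f(x)=x^{q}\}=\eHK(\mathcal O_{V,W})\,q^{d}+O\big(q^{d-1/2}\big).$$
\end{corollary}

\begin{proof}
Let $N>d$, and let $X\cong V$ be the image of $x\mapsto(x,f(x),\dots,f^{N}(x))$. The length in question is $\lambda_{q}(X)$. The map $\xi$ is a closed immersion that identifies $\eta$ with $f$, so \eqref{eq:fibre} holds with $R=k[V]$. It remains to apply Theorem~\ref{thm:geometric}.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:geometric} does not use the twisted Lang--Weil estimate of \cite{Hrushovski, SV}, and it recovers that estimate as follows. Let $V$ be an affine variety of dimension $d$ over $k$. Let $X_{0}\subseteq V\times V^{\varphi}$ be a locally closed affine subvariety whose projections are flat and quasi-finite, the first one having degree $\delta$. Put $X_{-1}=V$ and
$$X_{j}=X_{j-1}\times_{X_{j-2}^{\varphi}}X_{j-1}^{\varphi}\qquad(j\geq1).$$
Denote the two projections by $\xi:X_{j}\to X_{j-1}$ and $\eta:X_{j}\to X_{j-1}^{\varphi}$. They are flat and quasi-finite, and $\lambda_{q}(X_{N})$ is the length of the intersection of $X_{0}$ with the graph of Frobenius.

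Call a generic point $\zeta$ of $X_{j}$ {\em compatible} if $\eta(\zeta)=\xi(\zeta)^{\varphi}$. In that case, give it the weight $m(\zeta)[\kappa(\zeta):\kappa(\xi(\zeta))]$, where $m(\zeta)$ is the length at $\zeta$ of the fibre of $\eta$. Give the other generic points weight zero. For $j=N$, the dimension of $Q_{Z}$ is $q^{d}$ times the weight of $\zeta$. For a generic point $\zeta'$ of $X_{j-1}$, the length over $\mathcal O_{\zeta'}$ of the ring $\mathcal O_{\zeta'}\otimes_{k[X_{j-2}^{\varphi}]}\kappa(\zeta')^{\varphi}$ equals the weight of $\zeta'$. Decomposing this ring into local factors shows that the same length is the total weight of the points $\zeta$ with $\xi(\zeta)=\zeta'$. So the sum of all weights does not depend on $j$, and for $j=0$ it is $\delta$. Taking $N>d$, we find that the intersection has length $\delta q^{d}+O(q^{d-1/2})$.
\end{remark}

The exponent $d-1/2$ cannot be lowered, as the number of points of an elliptic curve shows. For a system with integer coefficients, one may also ask how the numbers $e_{h}(P)$ behave as the characteristic tends to infinity. By \eqref{eq:reduced}, this question includes the problem of the convergence of Hilbert--Kunz multiplicities under reduction modulo $p$, which our argument does not address.

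\end{document}
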